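\documentclass[10pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\sq}{\mathsf q}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Frustrated antiferromagnets near saturation]{Ground state energy and order by disorder in frustrated quantum antiferromagnets near saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider XXZ antiferromagnets of arbitrary spin $S$, with possibly frustrated exchange, in a magnetic field $h_s-\mu$ just below saturation. On three-dimensional Bravais lattices with non-degenerate magnon minima we prove that the ground state energy per site lies below that of the polarized state by $\frac{\mu^2}{2g}(1+o(1))$, where $g$ is determined by two-magnon scattering. This confirms predictions of Batyev--Braginskii and Nikuni--Shiba. On the triangular lattice we prove that the difference is
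$$\frac{\mu^2}{8\sqrt3\,\pi S}\Big(\log\frac{6S}{\mu}-\frac12+\kappa+o(1)\Big)$$
with an explicit constant $\kappa$. This precision resolves the classical degeneracy. For every $S$, ground states near saturation are locally coplanar above an explicit anisotropy $\Delta_c(S)<1$, in particular in the Heisenberg model, and locally of umbrella type below it.
\end{abstract}
\maketitle

\section{Introduction}

Ground states of frustrated quantum antiferromagnets are hard to study rigorously, since positivity methods are in general unavailable and the model has no small parameter at fixed spin. A strong magnetic field provides one. Above the saturation field $h_s$ all spins are aligned, and slightly below it the spin deviations, or magnons, are expected to form a dilute Bose gas.

This picture was made quantitative by Batyev and Braginskii \cite{BB}. Frustration typically gives the magnon dispersion several minima. Nikuni and Shiba \cite{NS} predicted that the scattering amplitudes between the minima determine both the energy and the spin structure. The theory is now a standard description of high-field experiments \cite{ZJB}. Its best-known test is the Heisenberg antiferromagnet on the triangular lattice, where coplanar and umbrella configurations have the same classical energy. Chubukov and Golosov \cite{CG} argued from the $1/S$ expansion that quantum fluctuations select the coplanar ones, an effect called order by disorder. The anisotropy at which the umbrella takes over near saturation was computed in \cite{YMD,SJC,MYD}. These works rely on formal expansions and numerics.

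Rigorous results are available for gases with a single minimum. The leading order of the continuum energy is due to Dyson \cite{Dy57} and Lieb and Yngvason \cite{LY3,LY2}. For the next order see \cite{YY,FS,BBCOS} in three dimensions and \cite{FGJMO} in two. The closest work to ours is that of Mokrza\'nski, Napi\'orkowski and Wojtkiewicz \cite{MNW}, who obtained the leading order for the three-dimensional Bose--Hubbard model with positive hopping amplitudes and on-site repulsion. The recent proofs of condensation for hard spheres and of spontaneous magnetization for the ferromagnet \cite{OA} also concern unfrustrated Hamiltonians. Order by disorder has been proved for certain reflection positive models at large spin and positive temperature \cite{BCS}. To our knowledge, the predictions above have remained open.

Here we prove them for every spin. In three dimensions we allow finite-range transverse couplings of either sign and any finite number of non-degenerate minima. On the triangular lattice the leading term does not distinguish the competing structures, so we determine the next term as well. Our statement on the spin structure is local: it concerns regions that contain a diverging number of magnons as $h\to h_s$. We do not prove long-range order, and we do not distinguish between different coplanar states.

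The lower bound builds on the central idea of \cite{MNW}: the kinetic energy in a Neumann box need not be diagonalized. After a square has been completed around the scattering solution, as in \cite{NNRT}, it suffices that this operator agrees with the periodic one away from the boundary and dominates an explicit Laplacian. Frustrated hopping has no obvious Neumann version, because deleting bonds can raise the energy. We construct one with exactly these two properties. In two dimensions we write the low-momentum Hamiltonian as a convex combination of two terms. One is symmetric in the minima and is evaluated using \cite{FGJMO}. The other has small weight and a magnified asymmetry, so the leading-order bound suffices for it.

Section~\ref{s:model} contains the model and the results. The upper and lower bounds in three dimensions are proved in Sections~\ref{s:up} and~\ref{s:low}. Section~\ref{s:tri} treats the triangular lattice, whose two-body problem is solved in the Appendix.

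\section{The model and the main results}\label{s:model}

Let $\Lambda=A\mathbb Z^d$, $d\in\{2,3\}$, be a Bravais lattice and $\Lambda_L=\Lambda/L\Lambda$. A \emph{cube} of side $m$ is a translate of $A\{1,\dots,m\}^d$. Integrals $\int dp$ use the normalized measure on the Brillouin zone. For spins of magnitude $S\in\frac12\mathbb N$ we consider
$$\mathcal H_L=\frac12\sum_{x,y\in\Lambda_L}\Big[J(x-y)(S^1_xS^1_y+S^2_xS^2_y)+J^z(x-y)S^3_xS^3_y\Big]-h\sum_xS^3_x .$$
The functions $J$ and $J^z$ are real, even, finitely supported and zero at the origin, and $J^z\ge0$. Put
$$\widehat J(p)=\sum_xJ(x)e^{-ip\cdot x},\qquad U=-\min\widehat J,\qquad \eps(p)=S\big(\widehat J(p)+U\big).$$
We assume that $\eps$ has finitely many zeros $Q_1,\dots,Q_r$, each with positive definite Hessian. Then $U>0$. We write $u_\alpha(x)=e^{iQ_\alpha\cdot x}$, and $\eps$ also denotes the operator with symbol $\eps(p)$ and kernel $\eps_{xy}$.

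Let $n_x=S-S^3_x$, $\NN=\sum n_x$ and $b_x=S_x^+/\sqrt{2S}$. Since $S_x^-S_x^+=2Sn_x-n_x(n_x-1)$, subtracting the energy of the polarized state from $\mathcal H_L$ leaves $H-\mu\NN$, where
$$\mu=h_s-h,\qquad h_s=S\big(U+\widehat{J^z}(0)\big),$$
$$H=\sum_{x,y}\eps_{xy}b_x^*b_y+\frac U2\sum_xn_x(n_x-1)+\frac12\sum_{x,y}J^z(x-y)n_xn_y\ \ge0 .$$
States with $n$ magnons are symmetric functions of $x_1,\dots,x_n$ that vanish when more than $2S$ points coincide. On such functions
\begin{equation}\label{first}
H=\sum_is_i\eps_is_i+\sum_{i<j}V(x_i-x_j),\qquad s_i=\Big(1-\frac{\#\{j\ne i:x_j=x_i\}}{2S}\Big)_+^{1/2},\qquad V=U\one_{\{0\}}+J^z .
\end{equation}
Our main object is the convex function
$$P(\mu)=-\lim_{L\to\infty}L^{-d}\inf\operatorname{spec}(H-\mu\NN).$$
The limit exists and is independent of boundary conditions, as the interactions are bounded and of finite range. The magnetization per site is $S-P'(\mu)$, with one-sided derivatives if necessary.

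We next define the scattering matrix. Let $W:\Lambda\to[0,\infty]$ be even and finitely supported, with $W(0)>0$. For the spin system the relevant choice is
\begin{equation}\label{W}
W(0)=\frac{2S}{2S-1}\,U,\qquad W(x)=J^z(x)\quad(x\ne0).
\end{equation}
For a symmetric complex $r\times r$ matrix $Z$ and a total momentum $K$, taken modulo the reciprocal lattice, put
$$f_K=\sum_{Q_\alpha+Q_\beta=K}Z_{\alpha\beta}u_\alpha,\qquad E_K(p)=\eps(p)+\eps(K-p),\qquad G_K^\nu(x,y)=\int\frac{e^{ip\cdot(x-y)}}{E_K(p)+\nu}\,dp .$$
Here $\nu>0$, and $\nu=0$ is allowed if $d=3$. We regard $f_K$ as a vector and $W^{-1},G_K^\nu$ as matrices on $\operatorname{supp}W$, and set
\begin{equation}\label{Gamma}
q_K=(W^{-1}+G_K^\nu)^{-1}f_K,\qquad \la Z,\Gamma^\nu Z\ra=\sum_K\la f_K,q_K\ra,\qquad g^\nu=\min_{z\in\mathbb C^r,\,|z|=1}\la z\otimes z,\Gamma^\nu z\otimes z\ra .
\end{equation}
For $d=3$ we write $\Gamma=\Gamma^0$ and $g=g^0$. Then $\Gamma^\nu=\Gamma+O(\sqrt\nu)$. Moreover $g>0$, because for $Z=z\otimes z$ the sum $\sum_K|f_K(0)|^2$ is the spatial mean of $|\sum z_\alpha u_\alpha|^4$, which is at least $1$.

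\begin{theorem}\label{t:3}
Let $d=3$ and let $W$ be given by \eqref{W}. As $\mu\downarrow0$,
$$P(\mu)=\frac{\mu^2}{2g}\big(1+O(\mu^{1/25})\big).$$
\end{theorem}

By convexity, the magnetization is $S-g^{-1}(h_s-h)(1+o(1))$.

By the \emph{triangular model} we mean the triangular lattice of unit spacing, with $J=1$ on nearest neighbors, $J=0$ otherwise, and $J^z=\Delta J$, $\Delta\ge0$. Here $h_s=3S(1+2\Delta)$. The zeros of $\eps$ are $\pm Q$, with $3Q=0$, and $\eps(\pm Q+k)=D|k|^2+O(|k|^3)$ with $D=3S/4$. Define
\begin{equation}\label{kappa}
\kappa_1=\log12+\frac{2\pi}{\sqrt3}\Big(\frac{2S}{1+2\Delta}-1\Big),\qquad \kappa_2=\log3+\frac{2\pi}{\sqrt3}\Big(\frac{2S}{2+\Delta}-\frac12\Big),
\end{equation}
$$c_S=\frac1{4\sqrt3\,\pi S},\qquad P_\kappa(\mu)=\frac{c_S\mu^2}2\Big(\log\frac{6S}\mu-\frac12+\kappa\Big).$$

\begin{theorem}\label{t:2}
In the triangular model, as $\mu\downarrow0$,
$$P(\mu)=P_\kappa(\mu)+o(\mu^2),\qquad \kappa=\max\Big\{\kappa_1,\frac{\kappa_1+\kappa_2}2\Big\}.$$
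\end{theorem}

We speak of \emph{two minima} if the zeros of $\eps$ are $\pm Q$ with $4Q\ne0$. In that case
\begin{equation}\label{two}
\la Z,\Gamma^\nu Z\ra=\Gamma^\nu_1\big(|Z_{++}|^2+|Z_{--}|^2\big)+2\Gamma^\nu_2|Z_{+-}|^2,\qquad g^\nu=\min\Big\{\Gamma_1^\nu,\frac{\Gamma^\nu_1+\Gamma^\nu_2}2\Big\}.
\end{equation}
A transverse spin profile $z_+e^{iQ\cdot x}+z_-e^{-iQ\cdot x}$ is an umbrella if $z_+z_-=0$, and is coplanar if $|z_+|=|z_-|$. To tell them apart, fix a primitive vector $a$ with $\sin(Q\cdot a)\ne0$. For a cube $B$ let $\NN_B=\sum_{x\in B}n_x$ and define the vector chirality per magnon
$$\chi_B=\frac1{2S\sin(Q\cdot a)\,\NN_B}\sum_{x,\,x+a\in B}\big(S^1_xS^2_{x+a}-S^2_xS^1_{x+a}\big),$$
with $\chi_B=0$ when $\NN_B=0$. Umbrellas correspond to $\chi_B=\pm1$ and coplanar states to $\chi_B=0$. We use cubes of side
\begin{equation}\label{m}
m=\lfloor\mu^{-3/8}\rfloor\quad(d=3),\qquad m=\lfloor\mu^{-1/2}|\log\mu|^{-1/3}\rfloor\quad(d=2).
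\end{equation}
Their mean number of magnons diverges as $\mu\downarrow0$.

\begin{theorem}\label{t:sel}
For $d=3$ and two minima, put $\sigma=1$ if $\Gamma_1<\Gamma_2$ and $\sigma=0$ if $\Gamma_1>\Gamma_2$. For the triangular model, put $\sigma=1$ if $\kappa_1>\kappa_2$ and $\sigma=0$ if $\kappa_1<\kappa_2$. In each of these cases, any normalized ground states $\psi_L$ of $\mathcal H_L$ satisfy
$$\lim_{\mu\downarrow0}\limsup_{L\to\infty}L^{-d}\sum_B\la\psi_L,(\chi_B^2-\sigma)^2\psi_L\ra=0,$$
where the sum runs over all cubes of side \eqref{m} in $\Lambda_L$.
\end{theorem}

By \eqref{kappa}, the coplanar case occurs in the triangular model for $\Delta>\Delta_c$ and the umbrella case for $\Delta<\Delta_c$, where $\Delta_c\in(0,1)$ solves
$$\frac{2S(1-\Delta_c)}{(1+2\Delta_c)(2+\Delta_c)}=\frac12-\frac{\sqrt3\log2}\pi .$$
This gives $1/\Delta_c\approx2.218$ for $S=\frac12$, and $1-\Delta_c\approx0.53/S$ for large $S$, in agreement with \cite{YMD,SJC,MYD}.

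Positive constants $c,C$ may depend on the model, but not on $\mu$ or on the sizes of boxes. All observables below conserve $\NN$. After averaging over translations we may therefore work with a translation invariant mixture $\la\cdot\ra$ of ground states with definite magnon numbers. The limit $L\to\infty$ is always taken first.

\section{The upper bound}\label{s:up}

In this section $d=3$. We prove the upper bound on the energy, that is,
\begin{equation}\label{up3}
P(\mu)\ge\frac{\mu^2}{2g}(1-C\mu^{1/25}).
\end{equation}

\subsection{Construction of the state}
Let $\rho=\mu/g$, and tile $\Lambda$ by cubes of side $R=\lfloor\rho^{-4/25}\rfloor$. Take $\nu=R^{-1/2}$, a minimizer $z$ in \eqref{Gamma}, and $Z=z\otimes z$. Set
$$u=\sqrt\rho\sum_\alpha z_\alpha u_\alpha,\qquad w_K=-(E_K+\nu)^{-1}q_K\in\ell^2(\Lambda),\qquad w(x,y)=\sum_Ke^{iK\cdot y}w_K(x-y).$$
The function $w$ is bounded uniformly in $\nu$. It is symmetric, because the map $f(x)\mapsto e^{iK\cdot x}f(-x)$ fixes $f_K$ and commutes with $E_K$ and $W$. On $\operatorname{supp}W$ we have $f_K+w_K=W^{-1}q_K$. With the convention $\infty\cdot0=0$, it follows that
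\begin{equation}\label{scat}
\sum_K\Big(\la w_K,E_Kw_K\ra+\sum_xW(x)|f_K(x)+w_K(x)|^2\Big)\le g^\nu\le g+CR^{-1/4}.
\end{equation}
Let $\tilde w(x,y)=w(x,y)$ if $x,y$ lie in the same cube, and $\tilde w(x,y)=0$ otherwise. Since $|\nabla E_K|^2\le CE_K$, Plancherel's theorem gives $\|w_K\|\le C\nu^{-1/4}$ and $\||x|w_K\|\le C\nu^{-3/4}$. Hence the squared norm of $w-\tilde w$ per site is at most
\begin{equation}\label{cut}
\frac CR\sum_{K,x}|x||w_K(x)|^2\le CR^{-1/2}.
\end{equation}
Put $F=u\otimes u+\rho\tilde w$. In each cube we take the normalized vector proportional to $1\oplus u\oplus2^{-1/2}F/s_1$, with components in the sectors $n=0,1,2$. If $S=\frac12$, then $F$ vanishes on the diagonal, and we set $F/s_1=0$ there. The trial state is the product of these vectors.

\subsection{Computation of the energy}
Before normalization, $b_y$ maps the vector of its cube $B$ to $u(y)\oplus F(y,\cdot)$. The squared norm of the vector is $1+\sum_B|u|^2+O(\rho^2R^6)$. Writing $v(y)=\sum_{x'}\tilde w(y,x')\overline{u(x')}$, we obtain $\la b_y\ra=u(y)+\rho v(y)+O(\rho^{5/2}R^6)$. Whether or not $x$ and $y$ share a cube,
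$$\la b_x^*b_y\ra=\overline{u(x)}u(y)+\rho\,\overline{u(x)}v(y)+\rho\,\overline{v(x)}u(y)+\rho^2\sum_{x'}\overline{\tilde w(x,x')}\tilde w(y,x')+O(\rho^3R^6).$$
The first three terms do not contribute to the kinetic energy per site, because $\eps u=0$. The potential energy is $\frac12\sum W(x-y)|F(x,y)|^2$, up to $O(\rho^3R^3)$ per site. The density is $\rho+O(\rho^2R^3)$.

The operator $\eps$ is bounded, $W$ is bounded off the origin, and $\tilde w=w$ on the diagonal. By \eqref{scat} and \eqref{cut}, replacing $\tilde w$ by $w$ therefore costs at most $C\rho^2R^{-1/4}$ per site. Cross terms between different $K$ have zero spatial mean. Thus
$$-P(\mu)\le\tfrac12g\rho^2-\mu\rho+C\rho^2(R^{-1/4}+\rho R^6),$$
which is \eqref{up3}.

\section{The lower bound}\label{s:low}

Sections~\ref{ss:div}--\ref{ss:an} apply to both $d=2$ and $d=3$.

\subsection{Division into sub-lattices}\label{ss:div}
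For a cube $B$, let $B^\circ$ consist of the $x\in B$ with $\eps_{xy}=0$ for all $y\notin B$.

\begin{lemma}\label{l:neu}
For cubes $B$ of large side $m$ there are operators $0\le t_B\le\max\eps$ on $\ell^2(B)$, covariant under translations, with the following properties.
\begin{enumerate}
\item[a)] $\eps\ge\sum_Bt_B$ for every family of disjoint cubes in $\Lambda$, or in $\Lambda_L$ with $L\ge2m$.
\item[b)] $t_Bf=\eps f$ if $f$ is supported in $B^\circ$.
\item[c)] The kernel of $t_B$ is spanned by $u_1,\dots,u_r$, and its $j$-th positive eigenvalue is at least $cj^{2/d}m^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\|\nabla f\|_B^2$ be the usual Neumann form along the primitive vectors. Define the quadratic form
$$\mathfrak n_B(f)=\min\Big\{\sum_\alpha\|\nabla f_\alpha\|_B^2:\ f=\sum_\alpha u_\alpha f_\alpha\text{ on }B\Big\}.$$
Split the Fourier transform of $f$ according to the nearest $Q_\alpha$. Since $\eps(p)\ge c\min_\alpha|p-Q_\alpha|^2$, we get
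\begin{equation}\label{nB}
\la f,\eps f\ra\ge c_0\sum_B\mathfrak n_B(f).
\end{equation}
The compression of $\eps$ to $B^\circ$ is positive definite. So there is a unique $f_B$ supported in $B^\circ$ with $\eps f_B=\eps f$ on $B^\circ$, and it depends only on $f|_B$. We define
$$\la f,t_Bf\ra=\la f_B,\eps f_B\ra+c_0\,\mathfrak n_B(f-f_B).$$
(The first term alone is a discrete Krein--von Neumann extension.) The functions $f_B$ and $f-\sum_Bf_B$ are mutually orthogonal for the form $\la\cdot,\eps\,\cdot\ra$. Applying \eqref{nB} to the last of them proves a), and a) for a single cube gives $t_B\le\max\eps$. If $f$ is supported in $B^\circ$, then $f_B=f$, so $\la f',t_Bf\ra=\la f'_B,\eps f\ra=\la f',\eps f\ra$. This is b).

We have $(u_\alpha)_B=0$ and $\mathfrak n_B(u_\alpha)=0$, hence $t_Bu_\alpha=0$. By \eqref{nB} applied to $f_B$, also $\la f,t_Bf\ra\ge\frac{c_0}2\mathfrak n_B(f)$. Consider the span of the products of the $u_\alpha$ with the first $j$ eigenfunctions of the usual Neumann Laplacian. Its dimension is at most $rj$, and the squared distance from any $f$ to it is at most $Cm^2j^{-2/d}\mathfrak n_B(f)$. The min-max principle gives c).
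\end{proof}

\subsection{Comparison with a Bose gas}
For $n$ particles in $B$ put
$$H_B=\sum_is_i(t_B)_is_i+\sum_{i<j}V(x_i-x_j),\qquad H_B(W)=\sum_i(t_B)_i+\sum_{i<j}W(x_i-x_j).$$
The second operator acts on all symmetric functions. Lemma~\ref{l:neu} a) and $V\ge0$ give $H\ge\sum_BH_B$.

To remove the factors $s_i$ we use a weight that goes back to Dyson \cite{Dy56}:
$$M(x_1,\dots,x_n)=\prod_x\prod_{k=0}^{n_x-1}\Big(1-\frac k{2S}\Big)_+^{1/2}.$$
We have $M=s_iM_i$, where the weight $M_i\le1$ of the other particles does not depend on $x_i$. For $W$ as in \eqref{W}, also $W(x_i-x_j)M^2\le V(x_i-x_j)$. Finally, $M=1$ unless two points coincide. Hence
\begin{equation}\label{dyson}
\la\psi,H_B\psi\ra\ge\la M\psi,H_B(W)M\psi\ra,\qquad\|\psi-M\psi\|^2\le U^{-1}\la\psi,H_B\psi\ra .
\end{equation}
Since $t_B$ is bounded and $\sum_i(1-s_i)^2\le2\sum_{i<j}\one(x_i=x_j)$, we also have the rough bound
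\begin{equation}\label{rough}
H_B\ge c\,H_B(\one_{\{0\}}).
\end{equation}

\subsection{Analysis on sub-lattices}\label{ss:an}
For a cube of side $m$ set
$$(\lambda,\nu)=(m,\,m^{-1})\quad(d=3),\qquad(\lambda,\nu)=(\log m,\,m^{-2}\log^4m)\quad(d=2),\qquad\bar q=\frac{m^{d-2}}\lambda .$$
For $d=3$ the potential $W$ is fixed. For $d=2$ it may depend on $m$, and we assume that it has fixed range and $W\le C/\log m$. In both cases $\|q_K\|\le C\bar q$ for $\|Z\|=1$, and $\int(\eps+\nu)^{-1}dp\le C/\bar q$.

The Gram matrix of the vectors $m^{-d/2}u_\alpha$ is $1+O(1/m)$. We identify $\ker t_B$ with $\mathbb C^r$ by symmetric orthonormalization. Let $\Pi$ project all $n$ particles onto $\ker t_B$.

\begin{prop}\label{p:box}
For large $m$ and $n\le\lambda^{1/2}$,
$$H_B(W)\ge m^{-d}\,\Pi\Big(\sum_{i<j}\Gamma^\nu_{ij}-Cn^2\bar q\lambda^{-1/3}\Big)\Pi\qquad\text{and}\qquad H_B(W)\ge cm^{-2}(1-\Pi).$$
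\end{prop}

\begin{proof}
The second inequality follows from Lemma~\ref{l:neu} c). We prove the first.

\emph{Step 1.} There is a polynomial $\mathsf p$ of degree $k\le C\nu^{-1/2}\log m$ with $|\mathsf p(x)-(x+\nu)^{-1}|\le1/m$ on $[0,x_0]$, where $x_0=2\max\eps$. In terms of Chebyshev polynomials it is given by
$$(x+\nu)\mathsf p(x)=1-\frac{T_{k+1}(1-2x/x_0)}{T_{k+1}(1+2\nu/x_0)}.$$
Let $B'$ be the cube obtained by removing from $B$ a boundary layer of width $Ck$. Then $|B'|=m^d(1-O(\lambda^{-1/3}))$. Define a linear map $\sq$ by
$$(\sq Z)(x,y)=m^{-d}\one_{B'}(y)\sum_Ke^{iK\cdot y}q_K(x-y).$$
Let $\|Z\|=1$. Viewed as a matrix in $x,y$, the function $\sq Z$ has operator norm at most $C\bar qm^{-d}$. Summing geometric series in $y$ gives
\begin{equation}\label{b1}
\la Z,\sq Z\ra=m^{-d}\big(\la Z,\Gamma^\nu Z\ra+O(\bar q\lambda^{-1/3})\big).
\end{equation}

\emph{Step 2.} Decomposition in the total momentum $K'$ gives
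$$\big\la\sq Z,\big(W^{-1}+(\eps_1+\eps_2+\nu)^{-1}\big)\sq Z\big\ra=m^{-2d}\int\Big\|(W^{-1}+G^\nu_{K'})^{1/2}\sum_K\widehat{\one_{B'}}(K'-K)q_K\Big\|^2dK' .$$
The function $K'\mapsto\la q_K,(W^{-1}+G_{K'}^\nu)q_K\ra$ is bounded by $C\bar q$ and equals $\la f_K,q_K\ra$ at $K'=K$. Its Lipschitz constant is at most $C\bar q\nu^{-1/2}$, since $|\nabla\eps|^2\le C\eps$. Moreover
$$\int|\widehat{\one_{B'}}|^2dp=|B'|,\qquad\int|p|\,|\widehat{\one_{B'}}|^2dp\le Cm^{d-1}\log m .$$
By Cauchy--Schwarz these bounds also control the cross terms between different $K$. So the expression above equals the right side of \eqref{b1}.

By Lemma~\ref{l:neu} b), $\mathsf p((t_B)_1+(t_B)_2)\sq Z=\mathsf p(\eps_1+\eps_2)\sq Z$. The same estimate therefore holds with $t_B$ in place of $\eps$.

Let $\Pi'$ project both particles off $\ker t_B$, and let $t^{(j)}$ be the positive eigenvalues of $t_B$. In the eigenbasis of $t_B$, each row of the matrix $\sq Z$ has norm at most $C\bar qm^{-d}$. Removing $\nu$ on the range of $\Pi'$ thus costs at most
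$$C\bar q^2m^{-2d}\sum_j\frac\nu{t^{(j)}(t^{(j)}+\nu)}\le C\bar q^2m^{-d}\cdot\begin{cases}\sqrt\nu,&d=3,\\ \log\log m,&d=2,\end{cases}$$
by Lemma~\ref{l:neu} c). We conclude that
\begin{equation}\label{b2}
\big\la\sq Z,\big(W^{-1}+\Pi'((t_B)_1+(t_B)_2)^{-1}\big)\sq Z\big\ra\le m^{-d}\big(\la Z,\Gamma^\nu Z\ra+C\bar q\lambda^{-1/3}\big).
\end{equation}

\emph{Step 3.} For a symmetric $F$ put $\phi=\Pi F$, $\Phi=\sum_{i<j}\sq_{ij}\phi$ and $T=\sum_i(t_B)_i$. We complete two squares:
\begin{align*}
\la F,W_{ij}F\ra&\ge2\re\la\sq_{ij}\phi,F\ra-\la\sq_{ij}\phi,W_{ij}^{-1}\sq_{ij}\phi\ra,\\
\la F,TF\ra+2\re\la\Phi,F\ra&\ge2\re\la\Phi,\phi\ra-\la\Phi,(1-\Pi)T^{-1}\Phi\ra .
\end{align*}
Decompose $\Phi$ according to the set of particles outside $\ker t_B$. This decomposition is orthogonal and is preserved by $T$. The component belonging to $\{i,j\}$ is $\Pi'_{ij}\sq_{ij}\phi$, to which \eqref{b2} applies. The component belonging to $\{i\}$ has norm at most $Cn\bar qm^{-d}\|\phi\|$, because $\ker t_B$ has dimension $r$. Together, the latter components cost at most
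$$Cn^3\bar q^2m^{2-2d}\|\phi\|^2=Cn^3\bar qm^{-d}\lambda^{-1}\|\phi\|^2 .$$
Adding the inequalities and using \eqref{b1} proves the claim.
\end{proof}

In the case of two minima, let $n_\pm$ be the occupation numbers of the two zero modes, and fix $\delta\in(0,1)$. Let $\Xi_B$ project onto the states in the range of $\Pi$ with
$$1\le n\le\lambda^{1/2},\qquad|(n_+-n_-)^2-\sigma n^2|\le\delta n^2 .$$
Here $\sigma=1$ if $\Gamma_1^\nu<\Gamma_2^\nu$ and $\sigma=0$ otherwise. Put $\mathfrak d=\min\{1,|\Gamma_1^\nu-\Gamma_2^\nu|/g^\nu\}$. For other sets of minima we put $\mathfrak d=0$.

\begin{cor}\label{c:box}
Suppose that $g^\nu\ge c\bar q$ and $c\le\mu m^2\lambda^{2/3}\le C$. Put $\bar n=\mu m^d/g^\nu$ and $\mathcal E=\mu\bar n/2$. For large $m$ and all $n$,
\begin{equation}\label{boxfinal}
H_B(W)\ge\mu n-\mathcal E(1+C\lambda^{-1/3})+\tfrac18\delta\mathfrak d\,\mathcal E\,(1-\Xi_B).
\end{equation}
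Moreover, for fixed $C_0\ge8$ and large $m$, we have $H_B(W)\ge C_0\mu n/8$ whenever $n\ge C_0\bar n$.
\end{cor}

\begin{proof}
The number $\bar n$ is of order $\lambda^{1/3}$, and $\mathcal E$ is of order $m^{-2}\lambda^{-1/3}$. Let $n\le n_0=\lceil C_0\bar n\rceil$. A convex combination of the bounds in Proposition~\ref{p:box}, with weight $C\lambda^{-1/3}$ on the second, gives
$$H_B(W)\ge\Pi\Big(m^{-d}\sum_{i<j}\Gamma_{ij}^\nu-C\mathcal E\lambda^{-1/3}\Big)\Pi+C_0\mu n(1-\Pi).$$
Up to $O(\bar q(n+1))$, the operator $\sum\Gamma^\nu_{ij}$ is the anti-Wick quantization of $\frac12\la z\otimes z,\Gamma^\nu z\otimes z\ra\ge\frac12g^\nu|z|^4$. It is therefore at least $\frac12g^\nu n^2-C\bar q(n+1)$. For two minima, \eqref{two} gives the exact formula
$$\sum_{i<j}\Gamma^\nu_{ij}=\tfrac12g^\nu n^2+\tfrac14|\Gamma^\nu_1-\Gamma_2^\nu|\,\big|(n_+-n_-)^2-\sigma n^2\big|-\tfrac12\Gamma_1^\nu n .$$
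Since $g^\nu n^2/(2m^d)-\mu n=\mathcal E((n/\bar n-1)^2-1)$, we obtain \eqref{boxfinal} for $n\le n_0$ by considering $n<\bar n/2$ and $n\ge\bar n/2$ separately.

The same bounds show that the energy of $n_0$ particles is at least $C_0\mu n_0/4$. For $n\ge n_0$, form $\lfloor n/n_0\rfloor$ groups of $n_0$ particles and drop all other terms, which are non-negative. This proves the last claim, and with it \eqref{boxfinal} for $n\ge n_0$.
\end{proof}

\begin{lemma}\label{l:chi}
For two minima and any state on $B$, we have $\la(\chi_B^2-\sigma)^2\ra\le C(\delta^2+m^{-1}+\la1-\Xi_B\ra)$.
\end{lemma}

\begin{proof}
We have $\chi_B=n^{-1}\sum_is_i\mathsf c_is_i$, where the one-body operator $\mathsf c$ is bounded and $\mathsf cu_\pm=\pm u_\pm$ away from the boundary of $B$. This formula defines $\chi_B$ on all symmetric functions. If all particles other than $i$ lie in $\ker t_B$, then $1-s_i$ has norm at most $C(n/m^d)^{1/2}$. Hence
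$$\big\|\big(\chi_B-(n_+-n_-)/n\big)\Xi_B\big\|\le Cm^{-1/2}.$$
As $\chi_B$ is bounded and $n_\pm$ commute with $\Xi_B$, we get $\|(\chi_B^2-\sigma)\Xi_B\|\le\delta+Cm^{-1/2}$.
\end{proof}

\subsection{Conclusion in three dimensions}
Let $m$ be as in \eqref{m}. We claim that \eqref{boxfinal} holds with $H_B$ on the left and a larger $C$. By \eqref{rough} and the last part of Corollary~\ref{c:box}, applied to the potential $\one_{\{0\}}$, we have $H_B\ge\mu n$ for $n\ge Cm^{1/3}$. This settles the claim for such $n$.

For smaller $n$ the right side of \eqref{boxfinal} has norm at most $C\mathcal E$. We may then assume $\la\psi,H_B\psi\ra\le C\mathcal E$, and \eqref{dyson} transfers the inequality with an additional error $C\mathcal E^{3/2}\le C\mathcal E\mu^{1/8}$.

Summing over disjoint cubes in a ground state, and using $g^\nu=g+O(m^{-1/2})$, we find
$$-P(\mu)\ge\frac{\mu^2}{2g}\Big(-1-C\mu^{1/8}+\tfrac18\delta\mathfrak d\limsup_{L\to\infty}\la1-\Xi_B\ra\Big).$$
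With \eqref{up3} this proves Theorem~\ref{t:3}. For two minima with $\Gamma_1\ne\Gamma_2$ it also gives $\la1-\Xi_B\ra\to0$ for each $\delta$. Lemma~\ref{l:chi} then proves Theorem~\ref{t:sel} for $d=3$.

\section{The triangular lattice}\label{s:tri}

Put $\LL=\log(1/\mu)$. We write $X\lesssim Y$ if $X\le C\LL^CY$. With $m$ from \eqref{m}, choose a multiple $\ell$ of $3m$ such that $\ell\sim\mu^{-1/2}\LL^4$, and put $\ell'=\ell\LL^{-2}$.

On the torus $\mathbb R^2/\ell\Lambda$ we study the Bose Hamiltonian
$$H_n(W)=T+\sum_{i<j}W_{ij},\qquad T=\sum_{i=1}^n\eps_i,$$
in two settings.
\begin{itemize}
\item[(L)] The one-body space is $\ell^2(\Lambda_\ell)$. The potential equals $W_0>0$ at the origin, $W_1\ge0$ on its six neighbors, and zero elsewhere, with $W_0,W_1\lesssim1$.
\item[(C)] The one-body space is $L^2(\mathbb R^2/\ell\Lambda;\mathbb C^2)$ and $\eps(p)=D|p|^2$. The potential is a fixed, non-zero, smooth, radial, compactly supported function $W\ge0$. Lebesgue measure is normalized so that a lattice cell has measure $1$.
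\end{itemize}
We denote by $W^S$ the potential \eqref{W}, except that for $S=\frac12$ we replace $W_0=\infty$ by $\LL^{20}$. In (C), let $\mathfrak a$ be the scattering length: the radial solution of $-2D\nabla^2\varphi+W\varphi=0$ is proportional to $\log(|x|/\mathfrak a)$ for large $|x|$. Put $\bar\kappa=-2\log\mathfrak a-2\gamma_E$, where $\gamma_E$ is Euler's constant. By scaling, every real value of $\bar\kappa$ occurs.

\subsection{Periodic boxes}
We use two localization procedures. Both rest on the IMS identity: for a real function $\zeta$,
\begin{equation}\label{ims}
\la\zeta f,\eps\zeta f\ra=\re\la\zeta^2f,\eps f\ra-\frac12\sum_{x,y}\eps_{xy}(\zeta(x)-\zeta(y))^2\overline{f(x)}f(y).
\end{equation}
In (C) the last term is replaced by $+D\|f\nabla\zeta\|^2$.

\emph{Unfolding.} Take $\zeta$ supported in a cube of side $\ell+\ell'$, with $\sum_{j\in\Lambda}\zeta(x+\ell j)^2=1$ and $|\nabla\zeta|\le C/\ell'$. For a normalized periodic $F$, the function $\tilde F=\zeta^{\otimes n}F$ is normalized in infinite space. By \eqref{ims} and $W\ge0$, its energy exceeds that of $F$ by at most $Cn\ell'^{-2}$.

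\emph{Restriction.} Take $0\le\zeta\le1$, equal to $1$ on a cube of side $\ell-2\ell'$, supported in a cube of side $\ell-\ell'$, and with $|\nabla\zeta|\le C/\ell'$. For an $N$-magnon vector $\psi$, and configurations $X$ of $n$ points and $Y$ of $N-n$ points, put
$$\psi_{n,Y}(X)=\binom Nn^{1/2}\prod_{x\in X}\zeta(x)\prod_{y\in Y}\sqrt{1-\zeta(y)^2}\;\psi(X,Y),\qquad F_{n,Y}(X)=\frac{M(X,Y)}{M(Y)}\psi_{n,Y}(X).$$
We view these as functions on the small torus. Let $\psi$ be drawn from a translation invariant mixture with density $\rho$ and $\la H\ra=eL^2$. We write $\sum$ for summation over $n,Y$ and averaging over $\psi$. Then $\sum\|\psi_{n,Y}\|^2=1$, $\sum n\|\psi_{n,Y}\|^2=\rho\|\zeta\|^2$, and
\begin{equation}\label{restr}
\sum\la F_{n,Y},H_n(W^S)F_{n,Y}\ra\le\|\zeta\|^2(e+C\rho\ell'^{-2}),\qquad\sum\|F_{n,Y}-\psi_{n,Y}\|^2\le C\ell^2e .
\end{equation}
Indeed, the ratio of weights is $s_i$ times a factor in $[0,1]$ that does not depend on $x_i$. So the kinetic energy is at most $\sum\zeta(x)\zeta(y)\eps_{xy}\la b_x^*b_y\ra$, which we estimate by \eqref{ims} and translation invariance. The potential is treated as in \eqref{dyson}. Finally, $F_{n,Y}=\psi_{n,Y}$ unless a site in $\operatorname{supp}\zeta$ is multiply occupied. The same construction works in the continuum with $M=1$.

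We now use the main theorem of \cite{FGJMO}. It states that scalar bosons in the plane, with kinetic energy $-\nabla^2$ and a potential of the type in (C) with scattering length $\mathfrak a$, have thermodynamic ground state energy per unit area
$$4\pi\rho^2y\Big(1-y|\log y|+\big(2\gamma_E+\tfrac12+\log\pi\big)y\Big)+o(\rho^2y^2),\qquad y=|\log(\rho\mathfrak a^2)|^{-1},\quad\rho\to0 .$$
In the Legendre transform of this convex function the maximizer is $\rho\sim\mu\LL/8\pi$. The transform therefore equals $\frac{\mu^2}{16\pi}(\log\frac8\mu-\frac12+\bar\kappa+o(1))$. Restoring $D$ and the cell area $\sqrt3/2$ gives $P_{\bar\kappa}(\mu)+o(\mu^2)$ per cell.

\begin{lemma}\label{l:cont}
Let $E^c(n)$ be the ground state energy in (C), and let $\mu'=\mu+O(\ell'^{-2})$. Then
$$\min_n\big(E^c(n)-\mu'n\big)=-\ell^2\big(P_{\bar\kappa}(\mu)+o(\mu^2)\big),$$
and minimizers satisfy $n\le C\LL^9$.
\end{lemma}

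\begin{proof}
The Hamiltonian does not act on $\mathbb C^2$, and its scalar ground state is positive and symmetric. So $E^c(n)$ is the scalar energy. Unfolding, and repeating the state in cubes of side $\ell+2\ell'$, gives the lower bound. Restricting a translation averaged thermodynamic ground state gives the upper bound. Both procedures change the volume and the chemical potential by factors $1+O(\LL^{-2})$, which changes $P_{\bar\kappa}$ by $o(\mu^2)$. The same lower bound at $2\mu'$ reads $E^c(n)-2\mu'n\ge-C\ell^2\mu^2\LL$. A minimizer has $E^c(n)\le\mu'n$, hence $n\le C\ell^2\mu\LL$.
\end{proof}

\subsection{Estimates near collisions}
From now on $n\le\LL^{12}$ and $\ell^{-2}\le\omega\lesssim\ell^{-2}$. Let $\one_{12}$ be the indicator of $|x_1-x_2|\le R_0$, where $R_0\ge1$ bounds the range of $W$. Cauchy--Schwarz in momentum space gives
\begin{equation}\label{sob}
\|\one_{12}F\|^2\le C\LL\,\la F,(\eps_1+\ell^{-2})F\ra .
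\end{equation}
We need derivatives $\partial$ along the set $\{x_1=x_2\}$. In (C) these are the components of $\nabla_1+\nabla_2$ and of $\nabla_l$, $l\ge3$. In (L) let $\mathsf T_x$ denote translation by $x$, and let $a_1,a_2$ be primitive vectors at angle $\pi/3$. We take the operators
\begin{itemize}
\item $1+\mathsf T_{a_1}+\mathsf T_{a_2}$ acting on $x_l$, $l\ge3$, for which $S\partial^*\partial=\eps_l$;
\item $\mathsf T_x\otimes\mathsf T_x-1$ acting on $(x_1,x_2)$, where $x$ runs through a basis of $\{x\in\Lambda:e^{iQ\cdot x}=1\}$.
\end{itemize}
Each $\partial$ commutes with $T$ and with functions of $x_1-x_2$, and $\partial^*\partial=\partial\partial^*\le CT$.

\begin{lemma}\label{l:reg}
There is $\eta\in(0,\frac12)$ such that the following holds in both settings. Let $F=(H_n(W)+\omega)^{-1}f$ with $\|f\|=1$. For distinct pairs $\{i,j\}\ne\{i',j'\}$ let $\varrho^2=1+|x_i-x_j|^2+|x_{i'}-x_{j'}|^2$. Then
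$$\|\varrho^{-1-\eta}F\|\le C\ell^{1-\eta},\qquad\|\one_{12}\,\partial F\|\lesssim\ell^{1-\eta/4}.$$
\end{lemma}

\begin{proof}
We work without the symmetry constraint. Since $W\ge0$, we have $\|F\|\le\ell^2$ and $\la F,(T+\omega)F\ra\le\ell^2$. Label the pairs so that $i\notin\{i',j'\}$ and $i'\notin\{i,j\}$. The four-dimensional Hardy inequality in $(x_i,x_{i'})$ gives
$$\varrho^{-2}\le C(\eps_i+\eps_{i'}+\ell^{-2}).$$
In (L), one first splits both momenta according to the nearest minimum, and applies the discrete Hardy inequality to each of the four pieces.

We now use an Agmon weight. By \eqref{ims} with $\zeta=\varrho^{-\eta}$, which depends on at most four variables,
$$\|\varrho^{-1-\eta}F\|^2\le C\la\zeta F,(H_n+\omega)\zeta F\ra\le C\|\varrho^{-2\eta}F\|+C\eta^2\|\varrho^{-1-\eta}F\|^2 .$$
For small $\eta$ the last term can be absorbed. H\"older's inequality gives $\|\varrho^{-2\eta}F\|\le\|\varrho^{-1}F\|^{2\eta}\|F\|^{1-2\eta}\le C\ell^{2-2\eta}$. This proves the first bound.

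Next let $\zeta$ be a cutoff in $x_1-x_2$, equal to $1$ up to distance $R=\ell^{\eta/4}$ and zero beyond $2R$. We have $\|\partial F\|\le C\ell$ and
$$(H_n+\omega)\partial F=\partial f+\sum_{\{i,j\}\ne\{1,2\}}[W_{ij},\partial]F .$$
The function $\zeta[W_{ij},\partial]F$ only involves values of $F$ at which both pairs $\{1,2\}$ and $\{i,j\}$ have separation at most $CR$. By the first bound its norm is $\lesssim R^2\ell^{1-\eta}$. Put $I^2=\la\zeta\partial F,(H_n+\omega)\zeta\partial F\ra$. Then $|\la\zeta^2\partial F,\partial f\ra|\le CI$, and \eqref{ims} yields
$$I^2\lesssim R^{-2}\ell^2+I+R^2\ell^{2-\eta}.$$
Thus $I\lesssim\ell^{1-\eta/4}$, and \eqref{sob} finishes the proof.
\end{proof}

\subsection{The Hamiltonian at low momenta}
Let $k_*=\ell^{-\eta/40}$. For $|k|\le k_*$, the label $(\pm,k)$ denotes the plane wave of momentum $\pm Q+k$ in (L), and the plane wave of momentum $k$ in the component $\pm$ in (C). Let $\Pi_<$ project all particles onto these modes. Since $3$ divides $\ell$, the labels identify the ranges of $\Pi_<$ in the two settings.

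Let $\Theta_{ij}$ be the projection defined by two conditions. The momentum $p_i+p_j$ lies within $k_*^8$ of a sum of two zeros of $\eps$, and every other momentum lies within $k_*^8$ of a zero of $\eps$. This projection commutes with $T$ and $W_{ij}$. For $\phi=\Pi_<\phi$ put
$$(Z^{12}_{\alpha\beta}\phi)(k,\dots)=\ell^{-1}\sum_{k_1+k_2=k}(\Theta_{12}\phi)\big((\alpha,k_1),(\beta,k_2),\dots\big),$$
and similarly for other pairs. With $g_{++}=g_{--}=g_1$ and $g_{+-}=g_{-+}=g_2$, define
$$H^\eff(g_1,g_2)=D\sum_i|k_i|^2+\sum_{i<j}\sum_{\alpha,\beta}g_{\alpha\beta}(Z^{ij}_{\alpha\beta})^*Z^{ij}_{\alpha\beta}.$$
The \emph{effective couplings} $g_1,g_2$ of $W$ are the amplitudes in \eqref{two}, computed with $\nu=0$ but with discs of radius $k_*$ around the zeros of $E_K$ removed from the integral. In (C) we take $E(p)=2D|p|^2$ and $f=1$, and $g_1=g_2$. By Lemma~\ref{l:A},
\begin{equation}\label{geff}
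\frac1{g_j}=c_S\Big(\log\frac4{k_*^2}+\kappa_j(W)+o(1)\Big),
\end{equation}
where $\kappa_j(W^S)=\kappa_j+o(1)$, and $\kappa_j(W)=\bar\kappa$ in (C).

The next proof uses a Schur complement; see \cite{BBCO} for a related use in the Bose gas.

\begin{prop}\label{p:red}
Let $H^\eff$ have the effective couplings of $W$, in either setting. There is $c>0$ such that, for small $\mu$ and self-adjoint $X$ on symmetric functions with $\|X\|\lesssim\mu$,
\begin{align*}
H_n(W)\ge X\quad&\Longrightarrow\quad H^\eff\ge\Pi_<X\Pi_<-\mu^{1+c},\\
H^\eff\ge\Pi_<X\Pi_<\quad&\Longrightarrow\quad H_n(W)\ge X-\mu^{1+c}.
\end{align*}
In (C) this also holds on the subspace of functions $\phi\otimes z^{\otimes n}$, for any fixed unit vector $z\in\mathbb C^2$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{res}
\omega\big\|(H_n+\omega)^{-1}-(H^\eff+\omega)^{-1}\Pi_<\big\|\lesssim k_* .
\end{equation}

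\emph{Step 1.} Let $H^\flat=T+\sum W_{ij}\Theta_{ij}$. We have $\sum_\partial\partial^*\partial\ge ck_*^{16}(1-\Theta_{12})$, and both sides commute with $\one_{12}$. Lemma~\ref{l:reg} therefore gives
$$\|\one_{12}(1-\Theta_{12})(H_n+\omega)^{-1}\|\lesssim k_*^{-8}\ell^{1-\eta/4}=k_*^2\ell .$$
By \eqref{sob}, $\|\one_{12}(H^\flat+\omega)^{-1}\|\lesssim\ell$. The resolvent identity shows that it suffices to prove \eqref{res} for $H^\flat$. Since $H^\flat\ge ck_*^2(1-\Pi_<)$, we also have
$$\omega\|(H^\flat+\omega)^{-1}(1-\Pi_<)\|\le C\sqrt\omega/k_*\le k_* .$$

\emph{Step 2.} Write $H^\flat=T+\mathcal T^*\mathcal T$ with $\mathcal TF=(W_{ij}^{1/2}\Theta_{ij}F)_{i<j}$, and let $G_>=(1-\Pi_<)(T+\omega)^{-1}$. Minimizing the quadratic form over the range of $1-\Pi_<$ shows that $\Pi_<(H^\flat+\omega)^{-1}\Pi_<$ is the inverse of
\begin{equation}\label{schur}
\Pi_<\big(T+\omega+\mathcal T^*(1+\mathcal TG_>\mathcal T^*)^{-1}\mathcal T\big)\Pi_< .
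\end{equation}
We examine the blocks of $\mathcal TG_>\mathcal T^*$. On the range of $\Theta_{ij}\Theta_{i'j'}$, for distinct pairs, every momentum lies within $2k_*^8$ of $\{0,\pm Q\}$. Hence $\|W_{ij}^{1/2}\Theta_{ij}\Theta_{i'j'}\|\lesssim k_*^8$. As $G_>\le Ck_*^{-2}$, the off-diagonal blocks have norm $\lesssim k_*^{14}$.

In a diagonal block, fix the total momentum $K'$ of the pair and the momenta of the other particles. Let $K$ be the sum of two zeros that is close to $K'$. In the relative coordinate the block is $W^{1/2}\mathsf GW^{1/2}$, where
$$\mathsf G(x,y)=\ell^{-2}\sum_p\frac{e^{ip\cdot(x-y)}}{E_{K'}(p)+\omega'},\qquad0\le\omega'\lesssim k_*^{16}.$$
The sum omits those $p$ for which both particles have low momentum. We replace $K'$ by $K$, $\omega'$ by $0$, and the sum by the integral that defines the effective couplings.

For $|p|\le k_*^{-1}$ the summand is bounded by $Ck_*^{-2}$, and its derivatives in $p,K',\omega'$ are bounded by $Ck_*^{-4}$. The changes in these parameters, the mesh $1/\ell$, and the displacement of the boundary of the omitted set are all $\lesssim k_*^8$. The resulting error is $\lesssim k_*^{-6}k_*^8$. The region $|p|>k_*^{-1}$ occurs only in (C), and contributes operators of norm at most $Ck_*^2$.

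Thus $\mathcal TG_>\mathcal T^*$ differs by $\lesssim k_*^2$ from the non-negative block diagonal operator obtained in this way. The inverse in \eqref{schur} changes by at most the same amount.

\emph{Step 3.} In $\mathcal T\phi$ the relative coordinate $x$ is bounded, and it enters through the factors $e^{i(Q_\alpha+k_i)\cdot x}$, or $e^{ik_i\cdot x}$ in (C). Replace $e^{ik_i\cdot x}$ by $1$. By Cauchy--Schwarz the error has norm $\lesssim k_*\|T^{1/2}\phi\|$. By \eqref{sob}, $\|\mathcal T\phi\|\lesssim\|(T+\omega)^{1/2}\phi\|$.

After this replacement the relative wave function is $f_K$ with $Z=Z^{ij}\phi$. This matrix is symmetric because $\phi$ is. The interaction in \eqref{schur} has therefore become that of $H^\eff$. Finally, $T=(1+O(k_*))D\sum|k_i|^2$ on the range of $\Pi_<$. So \eqref{schur} equals $H^\eff+\omega$ up to a relative form error $\lesssim k_*$, which proves \eqref{res}.

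\emph{Step 4.} Choose $\omega\ge2\|X\|$ and put $Y=(X+\omega)^{1/2}$. The inequality $H_n\ge X$ is equivalent to $\|Y(H_n+\omega)^{-1}Y\|\le1$. Likewise, $H^\eff\ge\Pi_<X\Pi_<$ is equivalent to $\|Y(H^\eff+\omega)^{-1}\Pi_<Y\|\le1$. By \eqref{res} these norms differ by $\lesssim k_*$, and both implications follow. In (C) the operators in \eqref{res} act trivially on the factors $\mathbb C^2$, which gives the last assertion.
\end{proof}

\subsection{The upper bound}
Fix $\bar\kappa<\kappa$ and a corresponding continuum potential, with effective coupling $\bar g$. Let $n$ be a minimizer in Lemma~\ref{l:cont} for $\mu'=\mu$, and let $g_1,g_2$ be the effective couplings of $W^S$. By \eqref{geff}, $\min\{g_1,(g_1+g_2)/2\}\le\bar g$ for small $\mu$.

Accordingly, choose $z=(1,0)$ or $z=(1,1)/\sqrt2$. On functions $\phi\otimes z^{\otimes n}$ the form of $H^\eff(g_1,g_2)$ is then at most that of $H^\eff(\bar g,\bar g)$. Applying Proposition~\ref{p:red} in both settings, with scalar $X$, we find that the ground state energy $E$ of $H_n(W^S)$ satisfies
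$$E\le E^c(n)+2\mu^{1+c}\le C\ell^2\mu^2\LL .$$

Let $F$ be a normalized ground state, and $\tilde F$ its unfolding. Let $\mathcal D$ be the set of configurations in which two distinct pairs have separation at most $1$. Since $F=(E+\omega)(H_n+\omega)^{-1}F$, Lemma~\ref{l:reg}, \eqref{ims} and \eqref{sob} give
\begin{equation}\label{small}
\|\one_{\mathcal D}\tilde F\|^2+\|\one(x_1=x_2)\,\eps_3^{1/2}\tilde F\|^2\le\mu^{1+c}.
\end{equation}
Obtain $F'$ from $\tilde F$ by setting it to zero on $\mathcal D$, and, if $S=\frac12$, wherever two points coincide. The latter operation removes a squared norm of at most $E\LL^{-20}$. As $T\le Cn\le C\LL^9$, the Bose energy of $F'/\|F'\|$ is at most $E+o(\ell^2\mu^2)$.

The function $\psi=F'/M$ is a spin state with $\|\psi\|\ge\|F'\|$. At most one pair interacts on its support, so its potential energy in \eqref{first} equals that of $F'$. Moreover $s_i\psi=F'/M_i$. If $S=\frac12$, then $M_i=1$ on the support. Otherwise
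$$M_i^{-2}\le1+\sum_{j<l,\ j,l\ne i}\one(x_j=x_l)$$
there, and by \eqref{small} the additional kinetic energy is $\lesssim\mu^{1+c}$.

We repeat $\psi/\|\psi\|$ in cubes of side $\ell+2\ell'$ and use Lemma~\ref{l:cont}. This gives $P(\mu)\ge P_{\bar\kappa}(\mu)-o(\mu^2)$. Since $\bar\kappa<\kappa$ was arbitrary,
\begin{equation}\label{up2}
P(\mu)\ge P_\kappa(\mu)-o(\mu^2).
\end{equation}

\subsection{The lower bound on the torus}
Tile $\Lambda_\ell$ by cubes $B$ of side $m$. Let $\Xi_B$ be defined with the value of $\sigma$ in Theorem~\ref{t:sel}. If $\kappa_1=\kappa_2$, omit all terms containing $\Xi_B$.

\begin{prop}\label{p:low}
Fix a small $\tau>0$ and let $\mu'=\mu+O(\ell'^{-2})$. For small $\mu$ and all $n\le\LL^{12}$,
$$H_n(W^S)\ge\mu'n-\ell^2\big(P_\kappa(\mu)+C\tau\mu^2\big)+c\delta\mu^2m^2\sum_B(1-\Xi_B),$$
where $c$ and $C$ do not depend on $\tau$ or $\delta$.
\end{prop}

\begin{proof}
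\emph{Step 1.} Choose $\bar\kappa$ so negative that the numbers $d_j=\kappa_j-\bar\kappa$ are positive and $\frac12<d_1/d_2<2$. Let $\bar g$ be the effective coupling of a corresponding continuum potential. Lemma~\ref{l:cont} and Proposition~\ref{p:red} give
\begin{equation}\label{c1}
H^\eff(\bar g,\bar g)\ge\mu'n-\ell^2\big(P_{\bar\kappa}(\mu)+o(\mu^2)\big).
\end{equation}

\emph{Step 2.} By the condition on $d_1/d_2$, there are $v_0,v_1>0$ with
$$\frac{2\pi}{\sqrt3}\frac S{v_0+v_1}=d_1,\qquad\frac{2\pi}{\sqrt3}\frac{2S}{4v_0+v_1}=d_2 .$$
Define a weak lattice potential $W'$ by $W'_0=6v_0/(\tau\LL)$ and $W_1'=v_1/(\tau\LL)$. Lemma~\ref{l:A} gives $\kappa_j(W')=\tau d_j\LL+O(1)$. For $\nu=m^{-2}\log^4m$ its amplitudes therefore satisfy
$$\frac1{\Gamma_j^\nu}=c_S\LL\big(1+\tau d_j+o(1)\big),\qquad\frac1{g^\nu}=c_S\LL\big(1+\tau(\kappa-\bar\kappa)+O(\tau^2)+o(1)\big).$$
If $\kappa_1\ne\kappa_2$, then $\mathfrak d\ge c\tau$, and $\Gamma_1^\nu<\Gamma_2^\nu$ exactly when $\kappa_1>\kappa_2$.

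For fixed $\tau$, Corollary~\ref{c:box} applies to $W'$. We sum it over the cubes and use Proposition~\ref{p:red}. With $g_j'$ the effective couplings of $W'$, we obtain for small $\mu$
\begin{equation}\label{c2}
H^\eff(g_1',g_2')\ge\mu'n-\tfrac12c_S\ell^2\mu^2\LL\big(1+\tau(\kappa-\bar\kappa)+C\tau^2\big)+c\delta\tau\LL\mu^2m^2\sum_B\Pi_<(1-\Xi_B)\Pi_< .
\end{equation}

\emph{Step 3.} The number $\LL_*=\log(4/k_*^2)$ is comparable to $\LL$. By \eqref{geff},
$$c_S(\bar g-g_j)=\frac{d_j+o(1)}{\LL_*^2},\qquad c_S(\bar g-g_j')\ge(1-C\tau)\frac{\tau d_j\LL}{\LL_*^2}.$$
Hence $g_j\ge(1-t)\bar g+tg_j'$ for $j=1,2$, where $t=(1+C'\tau)/(\tau\LL)$ with a suitable constant $C'$. The operator $H^\eff$ is affine and increasing in the couplings, so
$$H^\eff(g_1,g_2)\ge(1-t)H^\eff(\bar g,\bar g)+tH^\eff(g_1',g_2').$$
We insert \eqref{c1} and \eqref{c2}. The constant terms combine to
$$-\ell^2\Big(P_{\bar\kappa}(\mu)+\tfrac12c_S\mu^2(\kappa-\bar\kappa)+O(\tau\mu^2)\Big)=-\ell^2\big(P_\kappa(\mu)+O(\tau\mu^2)\big).$$
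The second implication of Proposition~\ref{p:red} gives the claim.
\end{proof}

\subsection{Conclusion}
Consider a translation invariant mixture of ground states on $\Lambda_L$, with density $\rho$ and $\la H\ra=eL^2$. Then $e\le\mu\rho$, and $e-\mu\rho\to-P(\mu)$ as $L\to\infty$.

We first control large particle numbers. In a cube $B$ of large side $m'$, apply Proposition~\ref{p:box} to two particles with potential $\one_{\{0\}}/\log m'$. By Lemma~\ref{l:A} their energy is at least $c/(m'^2\log m')$. Grouping particles into pairs and using \eqref{rough}, we get $H_B\ge cn/(m'^2\log m')$ for $n\ge2$. Hence
$$\rho'=m'^{-2}\la\NN_B\one(\NN_B\ge2)\ra\qquad\text{satisfies}\qquad\rho-m'^{-2}\le\rho'\le C\mu\rho\,m'^2\log m' .$$
Taking $m'^2\sim c/(\mu\LL)$ with small $c$ gives $\rho\le C\mu\LL$. Taking instead $m'^2\sim\mu^{-1}\LL^{-3}$ then gives $\rho'\le C\mu/\LL$.

Now apply the restriction procedure. The support of $\zeta$ is covered by $C\LL^{11}$ cubes of the latter size. If $n>\LL^{12}$, at least half of the $n$ particles share their cube with another particle. Therefore
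$$\sum_{n>\LL^{12}}n\|\psi_{n,Y}\|^2\le C\ell^2\mu/\LL .$$
These sectors have probability $o(1)$, and contribute $o(\ell^2\mu^2)$ to the expectation of $\mu n$. We drop their energy, which is non-negative.

In the other sectors we apply Proposition~\ref{p:low} to $F_{n,Y}$, with $\mu'=\mu+C\ell'^{-2}$. The operator on its right side has norm $\lesssim\mu$, and $\sum\|F_{n,Y}-\psi_{n,Y}\|^2\lesssim\mu$ by \eqref{restr}. So we may evaluate that operator on $\psi_{n,Y}$ instead, at a cost $\lesssim\mu^{3/2}$. For each cube $B$ on which $\zeta=1$ we have $\sum\la\psi_{n,Y},\Xi_B\psi_{n,Y}\ra=\la\Xi_B\ra$. The first inequality in \eqref{restr} now gives
$$\|\zeta\|^2(e-\mu\rho)\ge-\ell^2\big(P_\kappa(\mu)+C\tau\mu^2+o(\mu^2)\big)+c\delta\ell^2\mu^2\la1-\Xi_B\ra .$$
Since $\|\zeta\|^2=\ell^2(1+O(\LL^{-2}))$, it follows that
$$P(\mu)+c\delta\mu^2\limsup_{L\to\infty}\la1-\Xi_B\ra\le P_\kappa(\mu)+C\tau\mu^2+o(\mu^2).$$
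We combine this with \eqref{up2}, and let first $\mu\downarrow0$ and then $\tau\downarrow0$. This proves Theorem~\ref{t:2}. If $\kappa_1\ne\kappa_2$, it also shows that $\la1-\Xi_B\ra\to0$ for every $\delta$. Lemma~\ref{l:chi} then completes the proof of Theorem~\ref{t:sel}. \qed

\appendix

\section{The scattering problem on the triangular lattice}

For a potential as in (L) put $\widetilde W=SW_0/(6S+W_0)$ and
$$\kappa_1(W)=\log12+\frac{2\pi}{\sqrt3}\Big(\frac S{\widetilde W+W_1}-1\Big),\qquad\kappa_2(W)=\log3+\frac{2\pi}{\sqrt3}\Big(\frac{2S}{4\widetilde W+W_1}-\frac12\Big).$$
The potential \eqref{W} has $\widetilde W=\frac12$ and $W_1=\Delta$, which gives \eqref{kappa}.

\begin{lemma}\label{l:A}
As $\nu\to0$, uniformly in $W_0>0$ and $W_1\ge0$,
$$\frac1{\Gamma_j^\nu}=c_S\Big(\log\frac{6S}\nu+\kappa_j(W)\Big)+o(1).$$
The formula also holds, with $\nu=2Dk^2$, if one regularizes by removing discs of radius $k$ around the zeros of $E_K$. With this regularization it holds in (C) as well, with $\kappa_j(W)=\bar\kappa$.
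\end{lemma}

\begin{proof}
\emph{Step 1.} We need two integrals. As $s\downarrow0$,
\begin{equation}\label{ints}
\int\frac{dp}{6-\widehat J+s}=\frac1{4\sqrt3\pi}\log\frac{72}s+o(1),\qquad\int\frac{dp}{3+\widehat J+s}=\frac1{\sqrt3\pi}\log\frac9s+o(1).
\end{equation}
Write $3+\widehat J=|1+e^{i\theta}+e^{i\theta'}|^2$ and integrate over $\theta'$. Up to $o(1)$, the integrals become
$$\frac1\pi\int_0^\pi\frac{d\theta}{\big(16\sin^2\frac\theta2\,(3+\sin^2\frac\theta2)+8s\big)^{1/2}},\qquad\frac1\pi\int_0^\pi\frac{d\theta}{\big((1+2\cos\theta)^2+4s\big)^{1/2}} .$$
Split them at a distance $b$ from the singular points $0$ and $2\pi/3$, where $\sqrt s\ll b\ll1$. Up to $o(1)$, the inner and outer parts of the first are $\frac1{2\sqrt3\pi}\log(b\sqrt{6/s})$ and $\frac1{2\sqrt3\pi}\log(2\sqrt3/b)$. Those of the second are $\frac2{\sqrt3\pi}\log(b\sqrt{3/s})$ and $\frac2{\sqrt3\pi}\log(\sqrt3/b)$. This proves \eqref{ints}.

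Near each of its zeros, $E_K$ equals $2D$ times the squared distance, up to cubic terms. The two regularizations of $\int dp/E_K$ therefore differ by $o(1)$.

\emph{Step 2.} We use the variational formula
$$\la f,(W^{-1}+G)^{-1}f\ra^{-1}=\min\big\{\la q,(W^{-1}+G)q\ra:\la f,q\ra=1\big\}.$$
For $K=2Q$, a shift of the momentum by $Q$ turns $E_K$ into $S(6-\widehat J)$ and $f$ into $1$. By symmetry we may take $q=1-y$ at the origin and $q=y/6$ on its neighbors, so that $\widehat q=1-y(6-\widehat J)/6$. Since $1/W_0+1/(6S)=1/(6\widetilde W)$, we get
$$\frac1{\Gamma_1^\nu}=c_S\log\frac{72S}\nu-\frac1{6S}+\min_y\Big(\frac{(1-y)^2}{6\widetilde W}+\frac{y^2}{6W_1}\Big)+o(1).$$
For $K=0$ we have $E_K=2S(3+\widehat J)$ and $f=\sqrt2\cos(Q\cdot x)$. We take $\sqrt2q=1+y$ at the origin and $\sqrt2q=y/3$ on its neighbors, so that $\sqrt2\,\widehat q=1+y(3+\widehat J)/3$. Then
$$\frac1{\Gamma_2^\nu}=c_S\log\frac{18S}\nu-\frac1{12S}+\min_y\Big(\frac{(1+y)^2}{12\widetilde W}+\frac{y^2}{3W_1}\Big)+o(1).$$
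The minima are $1/(6\widetilde W+6W_1)$ and $1/(12\widetilde W+3W_1)$; if $W_1=0$, only $y=0$ is allowed. The errors are uniform, because $\widetilde W\le S$ keeps the minimizers bounded. This is the claim for (L).

\emph{Step 3.} In (C) the regularized kernel equals $2c_S\big(\log\frac2{k|x-y|}-\gamma_E\big)+O(k^2)$ on bounded sets. Let $q=W\varphi$, where $\varphi$ is the radial zero-energy solution normalized by $\int q=1$. By Newton's theorem, $\varphi=2c_S(q*\log|\cdot|-\log\mathfrak a)$. On the support of $W$ we therefore have
$$(W^{-1}+G)q=2c_S\Big(\log\frac2{k\mathfrak a}-\gamma_E\Big)+O(k^2)=c_S\Big(\log\frac4{k^2}+\bar\kappa\Big)+O(k^2).$$
Since $4/k^2=6S/\nu$, the lemma follows.
\end{proof}

\end{document}
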